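\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbf M}
\newcommand{\F}{\mathbf F}
\newcommand{\LL}{\mathbf L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title[Variational equivalence and the Weyl law for cycles]
{Variational equivalence between manifolds of equal volume and the Weyl
law for cycles of every dimension}
\author{Claude}
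\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare min-max problems for the area of mod $2$ cycles on different
Riemannian manifolds. We show that a family of $k$-cycles with a large
number $d$ of parameters can be transferred from a compact connected
$n$-manifold to any other one of the same volume. The transfer preserves
the fundamental cohomology class of the family, and increases its
maximal mass at most by a factor $1+o(1)$ and a term $o(d^{(n-k)/n})$.
The proof resembles a method devised for Ginzburg-Landau
vortices, in which a continuous model is compared with a discrete one at
a mesoscopic scale. We deduce Gromov's conjectured Weyl law for the
volume spectrum for all $1\le k\le n-1$. To our knowledge the cases
$2\le k\le n-2$ were open.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Almgren \cite{Al} discovered that the space of $k$-dimensional cycles of
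a compact Riemannian manifold $M^n$ has a rich topology, and Gromov
\cite{Gr1,Gr2} proposed to use it to define a nonlinear spectrum. With
$\Z_2$ coefficients this space carries a distinguished cohomology class
of degree $n-k$. The \emph{$p$-width} $\omega_p(M)$ is the least mass
bound for a family of $k$-cycles on which the $p$-th power of that class
does not vanish. The widths play the role of the eigenvalues of the
Laplacian. By the work of Gromov and Guth \cite{Gu} they grow like
$p^{(n-k)/n}$, and Gromov \cite{Gr2} conjectured the \emph{Weyl law}
\begin{equation}\label{weyl}
\lim_{p\to\infty}p^{-\frac{n-k}{n}}\,\omega_p(M)
=a(n,k)\Vol(M)^{\frac kn},
\end{equation}
with a constant independent of $M$.

Liokumovich, Marques and Neves \cite{LMN} proved \eqref{weyl} for
Euclidean domains and every $k$. On Riemannian manifolds they proved the
lower bound for every $k$, and the upper bound for $k=n-1$. The latter
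result led to the density and the equidistribution of minimal
hypersurfaces for generic metrics \cite{IMN,MNS}. In higher codimension,
Guth and Liokumovich \cite{GL} reduced the conjecture to parametric
forms of the isoperimetric and coarea inequalities, and settled the case
$n=3$, $k=1$. Following their strategy, Staffa \cite{St} settled $k=1$
in every dimension. We are not aware of a proof for $2\le k\le n-2$. The
purpose of this paper is to prove \eqref{weyl} for all $1\le k\le n-1$.

The difficulty is one of gluing. It is natural to cut $M$ into almost
flat pieces, to place them in a Euclidean domain, and to copy back to
$M$ an almost optimal family of that domain. The copies do not match
along the cuts. In codimension one they can be closed up at a cost
bounded by the area of the cuts. In higher codimension there is no such
bound. Moreover the repair has to depend continuously on a number of
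parameters which tends to infinity with $p$.

Our notion of equivalence comes from the theory of topological singularities.
Alicandro, Cicalese and Ponsiglione \cite{ACP} compared the
Ginzburg-Landau energy with lattice models through an order relation,
which they called \emph{variational equivalence}. Their key step is to
sample a configuration on a coarser, mesoscopic lattice, placed by a
mean value argument. The sampling preserves the singularities and the
leading order of the energy, so that an asymptotic result for one model
passes to the others. We make a similar comparison for whole families of cycles, sampling them by the deformation theorem. We
define an order relation between manifolds (Definition \ref{equiv}), and
in Theorem \ref{main} we prove that manifolds of equal volume are
equivalent. The Weyl law then passes from the cube to every manifold
(Theorem \ref{weylthm}).

For a family with $d$ parameters the relevant mesoscale is a small
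multiple of $d^{-1/n}$. A mod $2$ cycle lying on a lattice with this
spacing has small mass in any region of small volume, however it was
produced. On such a lattice, therefore, the pieces can be glued in an
arbitrary way. Two new problems arise. First, the good position for the
sampling depends on the parameter, and cannot be chosen continuously. We
let it jump, and show that all the jumps take place in cubes where the
family has a definite amount of mass. A linear interpolation formula
then restores continuity at a cost which is linear in $d$. This gives
Theorem \ref{coarse}, in which the family is left untouched on a closed
set $E$ and is made discrete outside, on a lattice that becomes finer
near $E$. Second, this operation multiplies the mass near $\partial E$
by a constant, and for some parameters all the mass may lie there. We
remove this loss by corrugating the boundaries of the pieces before
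copying them (Lemma \ref{corr}). The mass near $\partial E$ then becomes
negligible for all the parameters at once.

Several of our tools have well known antecedents. The decomposition into
almost flat pieces is that of \cite{LMN}. Chain maps associated with
families, and their interpolation one cell at a time, go back to
\cite{Al}; see also the localized families of \cite{GL}. The use of mod
$2$ cancellation on a lattice of spacing $d^{-1/n}$ is the principle of
the bend-and-cancel construction in \cite{Gu}. Approximations of a
single cycle at many scales appear in \cite{Yo}, and the corrugations
are a simple variant of those of Nash and Kuiper \cite{Na,Ku}.

Section \ref{overview} fixes the setting, and Section \ref{argument}
introduces the order relation. In Section \ref{discrete} we compare
continuous and discrete families. The equivalence theorem is proved in
Section \ref{mainsec} and the Weyl law in Section \ref{new}. Section
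\ref{comments} discusses the scope of the method.

\section{Overview of the problem}\label{overview}

Throughout the paper $1\le k\le n-1$, and $c:=n-k$ is the codimension.
By a \emph{manifold} we mean a compact connected Lipschitz domain in a
smooth Riemannian $n$-manifold. Closed manifolds are included. We write
$B(A,r)$ for the open $r$-neighborhood of a set or a point $A$.

\subsection{Cycles and families}
All chains are flat chains with coefficients in $\Z_2$ \cite{Fl}, so
that signs play no role. The mass of $T$ is $\M(T)$ and its mass measure
is $\|T\|$. We denote by $\ZZ(M)$ the group of $k$-chains of finite mass
with boundary supported in $\partial M$, modulo the chains supported in
$\partial M$. Masses are computed in the interior of $M$, and $\ZZ(M)$
is endowed with the flat norm
\[
\F(T):=\inf\{\M(R)+\M(S):\ \spt(T+R+\partial S)\subset\partial M\}.
\]
For every open set $O$ the map $T\mapsto\|T\|(O)$ is lower
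semicontinuous. We shall also use the isoperimetric inequality: a cycle
$T$ of any dimension with sufficiently small flat norm bounds a chain of
mass at most $C\,\F(T)$. In dimension $n$ this means that $T=0$.

A \emph{parameter space} $X$ is a union of faces of a cube $[0,1]^D$.
Every finite polyhedron is homeomorphic to such a space. Its
\emph{subdivisions} are the cell structures induced by the grids
$h\Z^D$, with $h$ a power of $1/2$.

\begin{definition}
A \emph{family} on $M$ is a continuous map $F:X\to\ZZ(M)$ with no
concentration of mass, that is,
\[
\lim_{r\to0}\ \sup\{\|F(x)\|(B(y,r)):\ x\in X,\ y\in M\}=0 .
\]
We set $\LL(F):=\sup_{x\in X}\M(F(x))$, which is finite.
\end{definition}

\subsection{The volume spectrum}
As in \cite{Gu}, a \emph{complex of cycles} on a subdivision of $X$ is a
linear map $\Phi$ which sends each $i$-cell to a $(k+i)$-chain and
satisfies $\partial\Phi=\Phi\partial$. In particular, vertices are sent
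to cycles. If $K$ is any linear map sending $i$-cells to
$(k+i+1)$-chains, then $\partial K+K\partial$ is a complex of cycles.

Let $F:X\to\ZZ(M)$ be continuous. On a fine subdivision, the
isoperimetric inequality gives a complex of cycles $\A$ which equals $F$
on the vertices and has small mass on all the other cells. If $z$ is a
$c$-cycle of $X$, then $\A(z)$ is either $0$ or the fundamental cycle
$[M]$. This defines the fundamental class
\[
\lambda(F)\in H^c(X;\Z_2),
\]
which does not depend on the choices; see \cite{Al,Gu}. It is additive
in $F$, invariant under homotopy, and natural with respect to maps of
parameter spaces. It vanishes if $\sup_x\F(F(x))$ is small enough, and
so it is preserved under uniform limits. It also vanishes if all the
cycles $F(x)$ are supported in one small closed cell, because $\A$ can
then be chosen in that cell. The $p$-width is
\[
\omega_p(M):=\inf\{\LL(F):\ F\text{ is a family on }M,\
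\lambda(F)^p\neq0\}.
\]
The only result on widths that we shall use is the following.

\begin{theorem}[Liokumovich, Marques and Neves \cite{LMN}]\label{cube}
The limit
\[
a(n,k):=\lim_{p\to\infty}p^{-c/n}\,\omega_p([0,1]^n)
\]
exists, and it is positive and finite.
\end{theorem}

\subsection{The discrete lattice}\label{lattice}
Let $M$ be closed. Subdividing a smooth triangulation, we fix a
decomposition of $M$ into finitely many smoothly embedded cubes, whose
parametrizations agree on common faces up to isometries. Let $\KK_j$ be
the complex obtained by dividing each of them into $2^{nj}$ equal cubes.
The closed $n$-cells of $\KK_j$ are called \emph{$j$-cubes}, and sums of
cells of $\KK_j$ are called \emph{$j$-cellular} chains. A $j$-cellular
chain is also $l$-cellular for every $l\ge j$.

We fix $s_0$ so that all $j$-cubes have diameter at most
$s_j:=2^{-j}s_0$. From now on $C$ denotes constants which depend only on
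$M$ and on this decomposition. The volume of an $i$-cell of $\KK_j$ is
comparable to $s_j^i$, and a ball of radius $s_j$ meets at most $C$
$j$-cubes. Since the coefficients lie in $\Z_2$,
\begin{equation}\label{apriori}
\|P\|(Q)\le Cs_j^k\quad\text{for every $j$-cellular $k$-chain $P$ and
every $j$-cube $Q$.}
\end{equation}
We recall the deformation theorem \cite{FF,Fl} in its local form (see
also \cite{Yo}).

\begin{lemma}\label{def}
Let $T$ be a chain of finite mass whose boundary is $j$-cellular or
zero. Then $T=P+\partial S$, where $P$ is $j$-cellular and, for every
Borel set $A$,
\[
\|P\|(A)+s_j^{-1}\|S\|(A)\le C\,\|T\|(B(A,3s_j)).
\]
\end{lemma}

Indeed, in the usual proof one projects radially in each cell of
dimension larger than $\dim T$, starting from the top dimension. The
center is chosen by a mean value argument which involves only the mass
in that cell. The boundary of $T$ is not moved, and no mass leaves the
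closed cell in which it lies. Thus the estimate in a $j$-cube involves
only the adjacent cubes, and we can sum over the cubes which meet $A$.

\section{The variational equivalence argument}\label{argument}

\subsection{An order relation between manifolds}
The following definition is modeled on the one in \cite{ACP}. The
maximal mass replaces the energy, and the class $\lambda$ replaces the
singularities.

\begin{definition}\label{equiv}
We write $M\preceq M'$ if for every $\eta>0$ there is $d_0$ with the
following property. Whenever $d\ge d_0$, $\dim X\le d$ and
$F:X\to\ZZ(M')$ is a family, there is a family $G:X\to\ZZ(M)$ such that
\begin{itemize}
\item[i)] $\LL(G)\le(1+\eta)\LL(F)+\eta\,d^{c/n}$;
\item[ii)] $\lambda(G)=\lambda(F)$.
\end{itemize}
The manifolds are \emph{variationally equivalent} if $M\preceq M'$ and
$M'\preceq M$.
\end{definition}

\subsection{Consequences for the widths}

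\begin{proposition}\label{conseq}
If $M\preceq M'$, then
\[
\limsup_{p\to\infty}p^{-c/n}\omega_p(M)\le
\limsup_{p\to\infty}p^{-c/n}\omega_p(M'),
\]
and the same holds for the lower limits.
\end{proposition}

\begin{proof}
Let $F$ be a family on $M'$ with $\lambda(F)^p\ne0$. Restriction to the
$cp$-skeleton of $X$ is injective on $H^{cp}$, so we may assume that
$\dim X\le cp$. For $p$ large, Definition \ref{equiv} with $d=cp$ gives
\[
\omega_p(M)\le(1+\eta)\,\omega_p(M')+\eta\,(cp)^{c/n}.
\]
We divide by $p^{c/n}$, and let $p\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Continuous and discrete families}\label{discrete}

In this section $M$ is closed and $\dim X\le d$, with $d\ge1$. The
constants $C$ never depend on $d$ or on $X$. Our goal is the following
result.

\begin{theorem}\label{coarse}
Let $E\subset M$ be closed, let $0<r\le s_0$, and let $F:X\to\ZZ(M)$ be
a family. There are a family $G:X\to\ZZ(M)$ with $\lambda(G)=\lambda(F)$
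and a continuous map $\pi:X\to X$ such that, for every $x\in X$, the
cycles $G(x)$ and $F(\pi(x))$ agree in $\inte E$, and
\[
\|G(x)\|(M\setminus\inte E)\le
C\Big(\|F(\pi(x))\|\big(B(\partial E,Cr)\big)
+r^{-c}\Vol(M\setminus E)+d\,r^k\Big).
\]
The constant $C$ does not depend on $E$, $r$ or $F$.
\end{theorem}

\subsection{From discrete to continuous families}
Every cell of a subdivision of $X$ is a product of intervals. A map
between two subdivisions is called a \emph{collapse} if, on each cell,
it sends some factors to vertices and maps each of the others onto an
edge by an increasing affine map. A collapse $\theta$ induces a chain
map $\theta_\#$, which vanishes on the cells whose dimension drops. A
cell is counted among its own faces.

\begin{lemma}\label{real}
There is a linear operator $\RR$ which associates with each $j$-cellular
complex of cycles $\Phi$ a map $\RR\Phi:X\to\ZZ(M)$, continuous in the
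mass norm. It does not depend on $j$, it satisfies $\RR\Phi(v)=\Phi(v)$
at the vertices, and $\RR(\Phi\theta_\#)=\RR\Phi\circ\theta$ for every
collapse $\theta$. If $x$ lies in a cell $\sigma$, then $\RR\Phi(x)$
depends only on the values of $\Phi$ on the faces of $\sigma$, and the
following hold.
\begin{itemize}
\item[a)] Let $W$ be the union of the supports of these values. Then
$\RR\Phi(x)$ is supported in $W$. It is the sum of a $j$-cellular cycle
supported in $W$ and of a cycle of mass at most $Cd\,s_j^k$.
\item[b)] Suppose that $\Phi=\partial K+K\partial$ on the faces of
$\sigma$, where the values of $K$ are $j$-cellular and involve at most
$N$ cells of $\KK_j$ altogether. Then
$\F(\RR\Phi(x))\le CNd\,s_j^{k+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N_l$ be the number of $l$-cubes. Divide $I=[0,1]$ into $N_l$ equal
intervals and assign one of them, $I(Q)$, to each $l$-cube $Q$. We do
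this for all $l$, in such a way that $Q'\subset Q$ implies
$I(Q')\subset I(Q)$. For $t\in I\cap N_l^{-1}\Z$ let $M_t$ be the union
of the $l$-cubes with $I(Q)\subset[0,t]$. This set does not depend on
$l$. Put $\Pi_tT:=T\res M_t$. The linear operator $\Pi_t$ does not
enlarge supports, and it preserves $l$-cellular chains when
$t\in N_l^{-1}\Z$. Moreover $\Pi_0=0$ and $\Pi_1$ is the identity.

Identify $\sigma$ with $I^m$, $m\le d$, keeping the order and the
orientation of the coordinates. For $t$ as above and for a face
$\sigma'$ of $I^{m-1}$ set
\begin{equation}\label{elim}
\Phi^t(\sigma'):=\Phi(\sigma'\times\{0\})
+\partial\,\Pi_t\Phi(\sigma'\times I)
+\Pi_t\Phi(\partial\sigma'\times I).
\end{equation}
This is a complex of cycles on $I^{m-1}$. For $t=0$ and $t=1$ it is the
restriction of $\Phi$ to $I^{m-1}\times\{t\}$. Given
$x=(t_1,\dots,t_m)$ with coordinates in $\bigcup_lN_l^{-1}\Z$, we
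eliminate $t_m,t_{m-1},\dots,t_1$ in turn by \eqref{elim}. We are left
with a $k$-cycle supported in $W$, which we call $\RR\Phi(x)$.

The operation \eqref{elim} is linear and commutes with restriction to
the faces of $I^{m-1}$. Hence the definitions on different cells agree.
It also preserves the property that $\Phi$ vanishes on all faces
containing a given coordinate direction, and in that case the value of
that coordinate is irrelevant. This proves the formula for collapses.

Suppose that $t,t'\in I(Q)$. Then $\Pi_t+\Pi_{t'}$ takes values in the
chains supported in $Q$, and so does $\Phi^t+\Phi^{t'}$. The remaining
eliminations are linear and do not enlarge supports. Changing one
coordinate at a time, we find that
\begin{equation}\label{local}
\spt\big(\RR\Phi(x)+\RR\Phi(x')\big)\subset Q_1\cup\dots\cup Q_m
\quad\text{if }t_i,t_i'\in I(Q_i)\text{ for all }i.
\end{equation}
Now let $x\in I^m$ be arbitrary, and let $x_l$ be obtained by rounding
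its coordinates down to $N_l^{-1}\Z$. For $l\ge j$ the cycle
$\RR\Phi(x_l)$ is $l$-cellular. By \eqref{local} and \eqref{apriori},
\[
\M\big(\RR\Phi(x_{l+1})+\RR\Phi(x_l)\big)\le Cd\,s_l^k .
\]
Since $k\ge1$ these bounds are summable, and we define $\RR\Phi(x)$ as
the limit in mass of $\RR\Phi(x_l)$. Its distance from $\RR\Phi(x_l)$ is
at most $Cd\,s_l^k$, which for $l=j$ gives a). If
$|x-x'|_\infty\le N_l^{-1}$, then \eqref{local} applies to $x_l$ and
$x_l'$, so that $\M(\RR\Phi(x)+\RR\Phi(x'))\le Cd\,s_l^k$. This proves
continuity.

For b), write $K=\sum_eK^e$, where $K^e$ is the component of $K$ along
the cell $e$ of $\KK_j$. By a), the cycle
$\RR(\partial K^e+K^e\partial)(x)$ is supported in the closed cell $e$
and has mass at most $Cd\,s_j^k$. It bounds a cone in $e$ of mass at
most $Cd\,s_j^{k+1}$. Summing over $e$ gives b).
\end{proof}

\subsection{From continuous to discrete families}
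We shall sample a family on all the lattices $\KK_j$, $j\ge j_0$, using
subdivisions $X_j$ of strictly decreasing meshes $h_j$. We first
describe some maps which relate these subdivisions.

For $q\in h_j\Z\cap(0,1]$ let $\theta_j$ be equal to $q-h_j$ on
$[q-h_j,q-h_{j+1}]$, and let it map $[q-h_{j+1},q]$ affinely onto
$[q-h_j,q]$. Acting on each coordinate, $\theta_j$ is a collapse from
$X_{j+1}$ to $X_j$. Fix a probability measure $\mathfrak m$ carried by
the dyadic rationals of $(0,1]$ and charging each of them, and set
$J_q:=[\mathfrak m((0,q)),\mathfrak m((0,q])]$. Let
$\pi_j:[0,1]\to[0,1]$ be the continuous nondecreasing map which sends
$J_q$ affinely onto $[q-h_j,q]$ for each $q\in h_j\Z\cap(0,1]$, and is
constant on each remaining interval. Then
\[
\pi_j=\theta_j\circ\pi_{j+1},
\]
and $\pi_j$ converges uniformly to a map $\pi$ fixing $0$ and $1$. We
let these maps act on each coordinate of $X$. In particular
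$\pi:X\to X$ is homotopic to the identity.

Denote by $\sigma_j(x)$ the smallest cell of $X_j$ containing
$\pi_j(x)$. Then $\theta_j(\sigma_{j+1}(x))=\sigma_j(x)$, and
\begin{equation}\label{near}
|v-\pi(x)|_\infty\le h_j\quad\text{for every vertex $v$ of }\sigma_j(x).
\end{equation}
Indeed, in one coordinate, $\pi_j(t)\in(q-h_j,q)$ implies $\pi(t)=q$,
while $\pi_j(t)=q$ implies $\pi(t)\in[q,q+h_j]$.

Set $\Lambda:=2^{n+3}$. A $j$-cube $Q$ is \emph{heavy} for a cycle $T$
if
\[
\|T\|(B(Q,\Lambda s_j))\ge\e_0s_j^k ,
\]
where $\e_0=\e_0(M)>0$ is fixed in the next proof. By bounded overlap,
for every set $A$,
\begin{equation}\label{count}
s_j^k\,\#\{\text{heavy $j$-cubes meeting }A\}
\le C\,\|T\|(B(A,2\Lambda s_j)).
\end{equation}

\begin{lemma}\label{sample}
Let $F:X\to\ZZ(M)$ be a family and let $j_0\ge0$. For $j\ge j_0$ there
are subdivisions $X_j$, $j$-cellular complexes of cycles $\Phi_j$ on
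$X_j$, and linear maps $H_j$ on the cells of $X_{j+1}$, with
$(j+1)$-cellular values, such that
\begin{equation}\label{homot}
\Phi_j\theta_{j\#}+\Phi_{j+1}=\partial H_j+H_j\partial ,
\end{equation}
and such that the following hold for every $x\in X$.
\begin{itemize}
\item[a)] If $\sigma$ is a face of $\sigma_j(x)$, every cell occurring
in $\Phi_j(\sigma)$, or in $H_{j-1}(\sigma)$ when $j>j_0$, lies in a
$j$-cube which is heavy for $F(\pi(x))$.
\item[b)] If $v$ is a vertex of $\sigma_j(x)$, then
$\F\big(\Phi_j(v)+F(\pi(x))\big)\le C(\LL(F)+1)s_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\mu_x:=\|F(x)\|$, and let $\delta>0$ be a small constant. Each
$x_0\in X$ has a neighborhood in which
\begin{equation}\label{nbhd}
\F(F(x)+F(x_0))\le\delta s_j^n,\qquad
\mu_{x_0}(A)\le\mu_x(B(A,2s_j))+\e_0s_j^k
\end{equation}
for all Borel sets $A$. For the second inequality, apply lower
semicontinuity to the finitely many open sets $B(\hat A,s_j)$, where
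$\hat A$ is a union of $j$-cubes. By compactness we can choose $h_j$ so
small that, for every vertex $v$ of $X_j$, there is a point $x_0=x_{v,j}$
for which \eqref{nbhd} holds whenever $|x-v|_\infty\le h_j$.

Let $Y$ be the mapping telescope of the collapses $\theta_j$. It has a
cell $(\sigma,j)$ for each cell $\sigma$ of $X_j$, and a cell
$(\sigma,j,j+1)$ for each cell $\sigma$ of $X_{j+1}$, with
\[
\partial(\sigma,j,j+1)=(\theta_{j\#}\sigma,j)+(\sigma,j+1)
+(\partial\sigma,j,j+1).
\]
We assign to these cells the \emph{levels} $j$ and $j+1$, respectively.
The boundary of an $i$-cell of level $j$ consists of at most $2i$ cells,
of level $j$ or $j-1$. We say that $x$ is \emph{close} to a cell $\xi$
of $Y$ if $|x-v|_\infty\le h_l$ for every vertex $(v,l)$ of $\xi$. Any
point of $\sigma$ is close to the cells built on $\sigma$, and a point
close to $\xi$ is close to all its faces.

Set $\A(v,j):=F(x_{v,j})$. By \eqref{nbhd} and the isoperimetric
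inequality we can extend $\A$, by induction on the dimension, to a
complex of cycles on $Y$ with $\M(\A(\xi))\le C\delta s_j^n$ for every
cell $\xi$ of level $j$ and dimension $i\ge1$. The chains vanish for
$i>c$, so that the number of steps and the number of terms in each
boundary are bounded in terms of $n$. This is why the constants do not
depend on $d$. Taking $\delta$ small in terms of $M$ and $\e_0$, we have
\begin{equation}\label{small}
\M(\A(\xi))\le\e_0s_j^{k+i}\qquad\text{for }i\ge1 .
\end{equation}

Again by induction on the dimension, we define chains $\Phi(\xi)$ and
$S(\xi)$ such that $\Phi(\xi)$ is $j$-cellular, $j$ being the level of
$\xi$, and
\begin{equation}\label{induct}
\A(\xi)+S(\partial\xi)=\Phi(\xi)+\partial S(\xi).
\end{equation}
If this holds on the faces of lower dimension, the left-hand side has
boundary $\Phi(\partial\xi)$, which is $j$-cellular. So we can apply
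Lemma \ref{def} to it, and $\partial\Phi(\xi)=\Phi(\partial\xi)$. We
claim that, if $\dim\xi=i\le c$ and $x$ is close to $\xi$, then for
every Borel set $A$
\begin{equation}\label{claim}
\frac{\|\Phi(\xi)\|(A)}{s_j^{i}}+\frac{\|S(\xi)\|(A)}{s_j^{i+1}}
\le C_i\Big(\mu_x\big(B(A,R_is_j)\big)+\e_0s_j^k\Big),
\end{equation}
where $R_i=2^{i+3}-3\le\Lambda$ and $C_i$ does not depend on $\e_0$. For
$i=0$ this follows from Lemma \ref{def} and \eqref{nbhd}. For $i\ge1$ it
follows from Lemma \ref{def}, from \eqref{small} and from \eqref{claim}
for the cells in $\partial\xi$, since $R_i=3+2R_{i-1}$.

If a cell of a $j$-cube $Q$ occurs in $\Phi(\xi)$, the left-hand side of
\eqref{claim} with $A=Q$ is at least $s_j^k/C$. We fix $\e_0$ so that
$2CC_i\e_0\le1$ for all $i\le c$. Then $Q$ is heavy for $F(x)$.

Set $\Phi_j(\sigma):=\Phi(\sigma,j)$ and
$H_j(\sigma):=\Phi(\sigma,j,j+1)$. Then \eqref{homot} holds. By
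\eqref{near}, the point $\pi(x)$ is close to $(\sigma,j)$ and to
$(\sigma,j-1,j)$ for every face $\sigma$ of $\sigma_j(x)$, which gives
a). Finally $\M(S(v,j))\le Cs_j\LL(F)$, and b) follows from
\eqref{induct} and \eqref{nbhd}.
\end{proof}

\subsection{Proof of Theorem \ref{coarse}}
Choose $j_0$ with $s_{j_0}\le r<2s_{j_0}$ and apply Lemma \ref{sample}.
Put $L:=\LL(F)$ and
\[
P_j:=\RR\Phi_j\circ\pi_j .
\]
By \eqref{homot} and Lemma \ref{real},
$P_j+P_{j+1}=\RR(\partial H_j+H_j\partial)\circ\pi_{j+1}$.

We first check that $P_j\to F\circ\pi$ uniformly. Let $v$ be a vertex of
$\sigma_j(x)$, and let $\kappa$ be a chain contraction of the cube
$\sigma_j(x)$ to $v$. On the faces of this cube, $\Phi_j$ is the sum of
the constant complex with value $\Phi_j(v)$ and of
$\partial K+K\partial$, where $K=\Phi_j\kappa$. By Lemma \ref{sample} a)
and \eqref{count}, $K$ involves at most $CLs_j^{-k}$ cells. Lemma
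\ref{real} b) gives $\F(P_j(x)+\Phi_j(v))\le CdLs_j$, and we conclude by
Lemma \ref{sample} b).

We now keep the correction from $P_j$ to $P_{j+1}$ only near $E$. Let
$u:=\dist(\cdot,E)$ and $r_j:=8\Lambda s_j$. Let $Z_j$ be the union of
the $j$-cubes at distance at most $r_j$ from $E$. Define
\[
K_j(\sigma):=H_j(\sigma)\res Z_{j+1},\qquad
a_j:=\RR(\partial K_j+K_j\partial)\circ\pi_{j+1},\qquad
G_J:=P_{j_0}+\sum_{j=j_0}^{J-1}a_j .
\]
As above, $\F(a_j(x))\le CdLs_j$. Hence the continuous maps $G_J$
converge uniformly, in the flat norm, to a continuous map $G$ with
values in the flat cycles.

The cycle $a_j(x)$ is supported in $Z_{j+1}\subset\{u<r_j\}$, and it
agrees with $P_j(x)+P_{j+1}(x)$ in $\{u<r_{j+1}\}$. Therefore
\begin{equation}\label{layers}
G_J=\begin{cases}
P_{j_0}&\text{in }\{u\ge r_{j_0}\},\\
P_j+a_j&\text{in }L_j:=\{r_{j+1}\le u<r_j\},\quad j_0\le j<J,\\
P_J&\text{in }\{u<r_J\}.
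\end{cases}
\end{equation}
Passing to the limit in the last line, we see that $G(x)$ and
$F(\pi(x))$ agree in $\inte E$.

\emph{The mass estimate.} Fix $x$, omit it from the notation, and set
$\mu:=\|F(\pi(x))\|$. By Lemma \ref{real} a), Lemma \ref{sample} a),
\eqref{apriori} and \eqref{count}, for every Borel set $A$,
\[
\|P_j\|(A)+\|a_j\|(A)\le C\mu(B(A,2\Lambda s_j))+Cd\,s_j^k .
\]
The sets $B(L_j,2\Lambda s_j)$ are contained in
$\{2\Lambda s_j<u<10\Lambda s_j\}$, so that each point belongs to at
most three of them. Summing over the layers in \eqref{layers} we obtain,
for $j_0\le l\le J$,
\begin{equation}\label{sum}
\begin{split}
\|G_J\|(A\cap\{u<r_l\})\le{}&
C\mu\big(B(A,2\Lambda s_l)\cap\{0<u<2r_l\}\big)\\
&+C\mu\big(B(A,2\Lambda s_J)\cap\{u<2r_J\}\big)+Cd\,s_l^k .
\end{split}
\end{equation}
The $j_0$-cubes which meet $\{u\ge r_{j_0}\}$ lie in $M\setminus E$, so
there are at most $Cr^{-n}\Vol(M\setminus E)$ of them. By
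\eqref{apriori} and Lemma \ref{real} a),
\begin{equation}\label{outer}
\|G_J\|(\{u\ge r_{j_0}\})\le Cr^{-c}\Vol(M\setminus E)+Cd\,r^k .
\end{equation}
In particular the masses of $G_J$ are bounded, and $G(x)\in\ZZ(M)$. Take
$l=j_0$ and $A=B(M\setminus\inte E,t)$ in \eqref{sum}, and add
\eqref{outer}. We let $J\to\infty$, using lower semicontinuity on the
open set $A$, and then $t\to0$. The second term in \eqref{sum} tends to
$C\mu(\partial E)$. Since $\{0<u<2r_{j_0}\}\subset B(\partial E,Cr)$, we
obtain the estimate of the theorem.

\emph{No concentration of mass.} Let $A=B(y,s_l)$, with $l\ge j_0$. For
$J\ge l$ we have $G_J=G_l$ in $\{u\ge r_l\}$. By the formula for
collapses, $G_l=\RR\Psi\circ\pi_l$ for an $l$-cellular complex of cycles
$\Psi$ on $X_l$. Hence $\|G_l\|(A)\le Cd\,s_l^k$ by Lemma \ref{real} a).
Together with \eqref{sum}, this yields
\[
\|G(x)\|(B(y,s_l))\le C\|F(\pi(x))\|(B(y,3\Lambda s_l))+Cd\,s_l^k ,
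\]
which tends to zero as $l\to\infty$, uniformly in $x$ and $y$.

\emph{The fundamental class.} Split $H_j+K_j$ into its components along
the cells of $\KK_{j+1}$. This writes $G_J+P_J$ as a finite sum of
continuous maps into $\ZZ(M)$, each supported in one fixed closed cell.
Thus $\lambda(G_J)=\lambda(P_J)$. In the limit,
$\lambda(G)=\lambda(F\circ\pi)=\lambda(F)$. \qed

\begin{remark}
For $E=\emptyset$ and $r$ of order $d^{-1/n}$ we get
$\LL(G)\le Cd^{c/n}$, which is the order of growth found by Guth
\cite{Gu}. The point of Theorem \ref{coarse} is that the given family is
kept on $E$, with no loss in the constant.
\end{remark}

\section{Variational equivalence between manifolds of equal volume}
\label{mainsec}

We can now state the main result.

\begin{theorem}\label{main}
If $\Vol(M)\le\Vol(M')$, then $M\preceq M'$. In particular, manifolds of
the same dimension and volume are variationally equivalent.
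\end{theorem}

Before proving it, we construct a first copy on $M$ of a family on $M'$.
The copy has almost the right mass on a set $E$ of almost full volume,
and very small mass near $\partial E$. Elsewhere its mass may be large.

\subsection{Corrugating the boundary}
Below, $\|D\Theta\|$ is the operator norm.

\begin{lemma}\label{corr}
Let $\Omega\subset\R^n$ be a compact smooth domain and let $\eta>0$.
There are a compact smooth domain $U$, with
$\Omega\subset U\subset B(\Omega,\eta)$, and a smooth embedding $\Theta$
of a neighborhood of $U$ into $\R^n$, such that
\[
|\Theta(y)-y|\le\eta\ \text{ and }\ \|D\Theta\|\le1+\eta\ \text{ in }U,
\qquad \|D\Theta\|\le\eta\ \text{ on }\partial U .
\]
\end{lemma}

\begin{proof}
Fix $\e>0$ with $(1+\e)^{n+2}\le\min\{2,1+\eta\}$ and $3\sqrt n\,\e<\eta$.
Let $\psi(t):=\alpha(2+\sin2\pi t)$. For $\alpha$ large, the function
$\min\{1+\e,\,\e\max\{1,|\psi'|\}\}$ has mean larger than one. So there
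is a smooth function $b:\R\to\R$ such that $b(t)-t$ is $1$-periodic and
\begin{equation}\label{stair}
0<b'\le1+\e,\qquad b'\le\e\max\{1,|\psi'|\}.
\end{equation}
Starting from $U_0=\Omega$ and from the identity $\Theta_0$, we
construct domains $U_1\subset\dots\subset U_n$ and embeddings
$\Theta_i=(\Theta_i^1,\dots,\Theta_i^n)$ of neighborhoods of $U_i$ such
that
\begin{equation}\label{inv}
\|D\Theta_i\|<(1+\e)^{i+1}\ \text{ in }U_i,\qquad
|\nabla_{\partial U_i}\Theta_i^l|<3\e\ \text{ on $\partial U_i$ for }l\le i .
\end{equation}
At each step the domain and the map will move by an arbitrarily small
distance.

Let $\Sigma:=\partial U_{i-1}$, let $\nu$ be its outer normal, and let
$\varphi$ be the restriction of $\Theta^i_{i-1}$ to $\Sigma$. For small
$\tau>0$ set
\[
U_i:=U_{i-1}\cup\{y+t\nu(y):\ y\in\Sigma,\
0\le t\le\tau\psi(\varphi(y)/\tau)\}.
\]
Let $q:U_i\to U_{i-1}$ be the nearest point projection. Let $\beta$ be
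the diffeomorphism of $\R^n$ which replaces the coordinate $z_i$ by
$\tau b(z_i/\tau)$, and consider $g:=\beta\circ\Theta_{i-1}\circ q$. If
$w$ is tangent to $\partial U_i$, then $v:=Dq\,w$ is tangent to
$\Sigma$, and the component of $w$ along $\nu$ is
$\psi'(\varphi/\tau)\,d\varphi(v)$. Thus
\[
|v|\le(1+O(\tau))|w|,\qquad |\psi'(\varphi/\tau)\,d\varphi(v)|\le|w|.
\]
Since $|d\varphi(v)|\le2|v|$, from \eqref{stair} we get
\[
|dg^i(w)|=b'(\varphi/\tau)\,|d\varphi(v)|\le2\e(1+O(\tau))|w| .
\]
For $l<i$ we have $dg^l(w)=d\Theta_{i-1}^l(v)$. Hence, for $\tau$ small,
$g$ satisfies the second inequality in \eqref{inv}.

The map $g$ is not injective, so we perturb $q$. Let $\chi$ be smooth,
with $\chi(t)=t$ for $t\le0$, $0\le\chi'\le1$, and $\chi$ constant for
$t\ge1$. For small $\gamma>0$ let $q_\gamma$ be the identity on
$U_{i-1}$, and in the tubular neighborhood of $\Sigma$ put
\[
q_\gamma(y+t\nu(y)):=
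y+\big(\gamma t+\gamma(1-\gamma)\chi(t/\gamma)\big)\nu(y).
\]
This is a smooth embedding, and $\|Dq_\gamma\|\le1+O(\tau)$ in $U_i$. As
$\gamma\to0$ it converges to $q$ uniformly, and in $C^1$ near
$\partial U_i$. Choosing first $\tau$ and then $\gamma$ small enough,
the map $\Theta_i:=\beta\circ\Theta_{i-1}\circ q_\gamma$ satisfies
\eqref{inv}.

Finally we perform one more step, in which $U$ is the closed
$\tau$-neighborhood of $U_n$ and $\beta$ is the identity. On
$\partial U$ the differential $Dq$ maps all of $\R^n$ into the tangent
space of $\partial U_n$. So
$\|D(\Theta_n\circ q)\|\le3\sqrt n\,\e(1+O(\tau))<\eta$ there, and
$\Theta:=\Theta_n\circ q_\gamma$ has the required properties.
\end{proof}

\subsection{Copying a family}

\begin{proposition}\label{copy}
Let $M$ be closed, let $\Vol(M)\le\Vol(M')$, and let $\e>0$. There are a
closed set $E\subset M$, with $\Vol(M\setminus E)\le\e$, and a number
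$r_*>0$ with the following property. For every family $F:X\to\ZZ(M')$
there is a family $F_1:X\to\ZZ(M)$ such that $\lambda(F_1)=\lambda(F)$
and, for all $x\in X$,
\[
\|F_1(x)\|(E)\le(1+\e)\M(F(x)),\qquad
\|F_1(x)\|(B(\partial E,r_*))\le\e\,\M(F(x)).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a map from $M$ to $M'$.} Let $\eta>0$ be small. Up to an
arbitrarily small volume, $M$ and $M'$ are covered by finitely many
disjoint smooth charts which are $(1+\eta)$-bi-Lipschitz. We fill them
with disjoint closed cubes of one small side length. Since
$\Vol(M)\le\Vol(M')$, we can select the same number of cubes
$V_i\subset M$ and $V_i'\subset\inte M'$, in such a way that the $V_i$
cover $M$ up to a volume $O(\eta)$. Finitely many disjoint discs in a
connected manifold can be moved into a given chart by an ambient
isotopy. So all the $V_i'$ lie in one open subset of $\inte M'$
diffeomorphic to $\R^n$, which we identify with $\R^n$.

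In the model cube we apply Lemma \ref{corr}, with a parameter at most
$\eta$, to a smooth domain $\Omega$ which almost fills it. By degree
theory, $\Theta(U)$ contains all the points of $\Omega$ except those
near $\partial\Omega$. We may therefore assume that $U$ and $\Theta(U)$
lie in the open cube, and that $\Theta(U)$ fills all but a fraction
$\eta$ of its volume. Let $E$ be the union of the copies of $\Theta(U)$
in the cubes $V_i$, so that $\Vol(M\setminus E)=O(\eta)$. Reading
$\Theta^{-1}$ as a map from a part of $V_i$ to $V_i'$, we obtain a
smooth embedding $f_0$ of a neighborhood of $E$ into $M'$. In the
metrics of $M$ and $M'$,
\begin{equation}\label{expand}
\|(df_0)^{-1}\|\le1+O(\eta)\ \text{ on }E,\qquad
\|(df_0)^{-1}\|\le O(\eta)\ \text{ on }\partial E .
\end{equation}
After shrinking that neighborhood, we extend $f_0$ to a smooth map
$M\to\R^n$.

Let $f$ be the piecewise affine interpolation of $f_0$ on the
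barycentric subdivision of $\KK_j$, with the values at the vertices
slightly perturbed so that $f$ is injective on each $n$-simplex. The
simplices have finitely many shapes. Hence, for $j$ large, $f-f_0$ is as
small as we wish in the Lipschitz norm. It follows that $f$ is a
bi-Lipschitz embedding of an open set $O\supset B(E,r_*)$, for some
$r_*>0$, and that the two bounds \eqref{expand} hold for $f$ almost
everywhere in $O$ and in $B(\partial E,r_*)$, respectively.

\emph{Step 2: pulling back chains.} Call a polyhedral chain in $\R^n$
\emph{generic} if all its faces are transversal to the images under $f$
of all the simplices. For such a chain set
\[
f^\#T:=\sum_\Delta\big((f|_\Delta)^{-1}\big)_\#\big(T\res f(\Delta)\big),
\]
where $\Delta$ ranges over the $n$-simplices. The boundary terms created
by the cuts cancel, because each $(n-1)$-simplex belongs to exactly two
$n$-simplices. Thus $\partial f^\#T=f^\#\partial T$ and
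$\M(f^\#T)\le C_f\M(T)$, with $C_f$ depending on $f$.

Almost every translate of a polyhedral chain is generic. Let $T$ be
generic and let $T=R+\partial S$, with $R$ and $S$ polyhedral. Translate
$R$ and $S$ by a small generic vector, and add to them the prisms swept
by $\partial T$ and $T$. This gives a generic decomposition of $T$ with
almost the same mass. Hence $\F(f^\#T)\le C_f\F(T)$, and $f^\#$ extends
by continuity to all flat chains. By polyhedral approximation, the
extension has the following properties:
\begin{itemize}
\item[--] it commutes with $\partial$, and vanishes on chains supported
away from $f(M)$;
\item[--] $\|f^\#T\|(V)\le C_f\|T\|(f(\overline V))$ for every open set
$V\subset M$;
\item[--] in $O$, the chain $f^\#T$ is the push-forward of $T\res f(O)$
by $(f|_O)^{-1}$.
\end{itemize}
For a chain $T$ of finite mass in $M'$ we put $f^\#T:=f^\#(T\res O')$,
where $O'$ is a bounded open neighborhood of $f(M)$ in $\R^n$. By the
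first property, $\spt(T+R+\partial S)\subset\partial M'$ implies
$f^\#T=f^\#R+\partial f^\#S$, and $f^\#$ maps $\ZZ(M')$ continuously
into $\ZZ(M)$.

Set $F_1:=f^\#\circ F$. By the second property, $F_1$ has no
concentration of mass. Applying $f^\#$ to the complex of cycles which
defines $\lambda(F)$, and using $f^\#[M']=[M]$, we see that
$\lambda(F_1)=\lambda(F)$. The two mass estimates follow from the third
property and from Step 1, if $\eta$ is small enough.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume first that $M$ is closed. Let $C$ be the constant of Theorem
\ref{coarse}, which depends only on $M$. Given $\e>0$, let $E$ and $r_*$
be as in Proposition \ref{copy}. Set
\[
r:=(\e/d)^{1/n},
\]
and choose $d_0$ so that $r\le s_0$ and $Cr\le r_*$ for $d\ge d_0$. Let
$F$ be a family on $M'$ with $\dim X\le d$. We apply Proposition
\ref{copy} to $F$, and then Theorem \ref{coarse} to $F_1$. The resulting
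family $G$ satisfies $\lambda(G)=\lambda(F)$ and
\[
\begin{split}
\LL(G)&\le(1+\e)\LL(F)+C\big(\e\,\LL(F)+\e\,r^{-c}+d\,r^k\big)\\
&=(1+\e+C\e)\,\LL(F)+2C\e^{k/n}d^{c/n}.
\end{split}
\]
Since $C$ does not depend on $\e$, this proves $M\preceq M'$.

Now let $\partial M\neq\emptyset$ and let $\eta>0$. We enlarge $M$ to a
smooth domain and take its double. Choosing a metric which is small away
from $M$, we obtain a closed manifold $\hat M$ which contains $M$
isometrically and satisfies $\Vol(\hat M)\le(1+\eta)\Vol(M)$. After
multiplying its lengths by $(1+\eta)^{-1/n}$, we can apply the closed
case to $\hat M$. Returning to the original metric multiplies masses by
$(1+\eta)^{k/n}$. Finally, the restriction $T\mapsto T\res\inte M$ is
continuous from $\ZZ(\hat M)$ to $\ZZ(M)$, does not increase the mass
measure, and preserves the class $\lambda$. As $\eta$ is arbitrary,
$M\preceq M'$. \qed

\section{New results for the asymptotics of the volume spectrum}
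\label{new}

\begin{theorem}[Weyl law]\label{weylthm}
Let $1\le k\le n-1$, and let $M$ be a compact connected Riemannian
$n$-manifold, with or without boundary. The $p$-widths of the mod $2$
$k$-cycles of $M$ satisfy
\[
\lim_{p\to\infty}p^{-\frac{n-k}{n}}\,\omega_p(M)
=a(n,k)\Vol(M)^{\frac kn}.
\]
\end{theorem}

\begin{proof}
Let $Q$ be a Euclidean cube with $\Vol(Q)=\Vol(M)$. By scaling,
$\omega_p(Q)=\Vol(M)^{k/n}\omega_p([0,1]^n)$. By Theorem \ref{main}, $M$
and $Q$ are variationally equivalent. The conclusion follows from
Proposition \ref{conseq} and Theorem \ref{cube}.
\end{proof}

\begin{remark}
The relation $M\preceq Q$ gives the upper bound, which is the new part
of the statement. The relation $Q\preceq M$ gives another proof of the
lower bound of \cite{LMN}. Since $a(n,k)>0$, Theorem \ref{weylthm} and
Proposition \ref{conseq} also give the converse of Theorem \ref{main}:
one has $M\preceq M'$ if and only if $\Vol(M)\le\Vol(M')$.
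\end{remark}

\section{Further extensions and conclusions}\label{comments}

\subsection{Other cohomology classes}
Theorem \ref{main} preserves the parameter space and the class $\lambda$
itself, not only the nonvanishing of a power. It therefore compares the
min-max values attached to any class of degree $d$ built from $\lambda$
by cup products and Steenrod squares, with an additive error
$o(d^{c/n})$. This is sharp information only when those values are of
order $d^{c/n}$. For general towers of Steenrod squares they are smaller
\cite{Gu}, and a finer estimate than Lemma \ref{real} would be needed.

\subsection{Questions left open}
Our argument avoids the parametric inequalities conjectured in \cite{GL},
and we do not claim to prove them. It does not determine $a(n,k)$, and
it gives no rate of convergence, since we have not estimated the number
$r_*$ in terms of $\e$. Finally, the finiteness of the coefficient group
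enters through \eqref{apriori}, so that the proof does not apply to
integer cycles.

\end{document}
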